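\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage[margin=30mm]{geometry}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}{Question}
\newtheorem{Theorem1}{Theorem}

\newcommand{\Mon}{\mathfrak C}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Th}{Th}

\title{Shifts, Borel completeness and Martin's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every small theory with a definable shift is Borel complete. Hence every countable complete theory with a definable shift has $2^{\aleph_0}$ countable models. This removes the assumption of weak quasi-o-minimality from a theorem of Moconja and Tanovi\'c and answers their question on increasing functions. For the successor function of a $0$-definable discrete order, definable Skolem functions can replace smallness. Finally, we construct a weakly o-minimal theory with only countably many countable models for which Martin's conjecture fails.
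\end{abstract}

\maketitle

\section{Introduction}

This paper is about the countable models of a countable complete theory $T$ in which some linear order carries a definable analogue of the successor function. Let $(D,<)$ be a definable\footnote{Unless stated otherwise, definable means definable with parameters in $\Mon^{eq}$.} linear order, and let $(S_x\mid x\in D)$ be a definable family of convex sets with $x=\min S_x$. Put $S^1_x=S_x$ and $S_x^{n+1}=\bigcup_{t\in S_x^n}S_t$. Following Moconja and Tanovi\'c \cite{MT1}, we call $S_a$ a \emph{shift} if the sets $S_a^n$ strictly increase with $n$.

The main theorem of \cite{MT1} is that $I(T,\aleph_0)=2^{\aleph_0}$ when $T$ is weakly quasi-o-minimal and has a definable shift. Its proof depends on the forking theory of weakly o-minimal types. Question 1 of \cite{MT1} asks whether the same conclusion holds for an arbitrary linearly ordered theory with a definable increasing function $f$ satisfying $x<f(x)$. The sets $S_x=[x,f(x)]$ are then shifts, so our main result answers the question affirmatively.

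\begin{Theorem1}\label{Thm_main}
Let $T$ be any countable complete theory with a definable shift. Then $I(T,\aleph_0)=2^{\aleph_0}$. Moreover, if $T$ is small, then $T$ is Borel complete.
\end{Theorem1}

Two earlier counting theorems are close to the first assertion. Alibek, Baizhanov and Zambarnaya \cite{ABZ} obtain $2^{\aleph_0}$ countable models from a quasi-successor formula on the locus of a complete type; see also \cite[Theorem 3.3]{BZ}, and \cite[Section 2]{MT2} for a comparison with shifts. We do not use their theorem. Tanovi\'c \cite{Tan} obtains $2^{\aleph_0}$ countable models from an infinite definable discrete order, and we do use his description of types in that case.

The main advance is the second assertion. It says that the isomorphism problem is as complicated as possible, and this does not follow from the number of models. For o-minimal theories, Borel complexity was determined by Rast and Sahota \cite{RS}. Tanovi\'c \cite[Question 1]{Tan} asked whether every theory that interprets an infinite discrete order is Borel complete. He pointed to two obstacles, both present already for small theories: naming parameters, and passing from a definable set to the whole model. Theorem \ref{Thm_main} answers his question for small theories. The next theorem answers it for a class of theories that need not be small.

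\begin{Theorem1}\label{Thm_Skolem}
Suppose that $T$ has definable Skolem functions and a $0$-definable infinite discrete linear order on a set of real tuples. Then $T$ is Borel complete.
\end{Theorem1}

This applies, for example, to the theory of every expansion of $(\omega,<)$ in a countable language. For completions of Peano arithmetic it is due to Coskey and Kossak \cite{CK}. That such theories have $2^{\aleph_0}$ countable models is a case of a theorem of Shelah \cite{Sh}, from whose work Clemens and Coskey \cite[Section 9]{CC} derived lower bounds on Borel complexity. We have not been able to remove the additional hypotheses altogether.

\begin{Question}
Is every non-small theory with a definable shift Borel complete?
\end{Question}

Shifts were introduced as a step toward Vaught's and Martin's conjectures for weakly quasi-o-minimal theories. Let $L_1(T)$ be the least fragment of $L_{\omega_1,\omega}$ that contains the first-order formulae and the conjunction of each complete type over $\emptyset$. Martin's conjecture predicts that if $I(T,\aleph_0)<2^{\aleph_0}$, then every countable model of $T$ is determined up to isomorphism by its $L_1(T)$-theory; see \cite[Section 2]{PT}. In \cite{MT2} the absence of shifts is used to prove it for almost $\aleph_0$-categorical weakly quasi-o-minimal theories. We show that no further non-structure theorem can extend this to the whole class.

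\begin{Theorem1}\label{Thm_Martin}
There is a weakly o-minimal theory $T$ with $I(T,\aleph_0)\leqslant\aleph_0$ that has two non-isomorphic countable models with the same $L_1(T)$-theory. In particular, Martin's conjecture is false.
\end{Theorem1}

We know of no earlier counterexample. Vaught's conjecture for weakly quasi-o-minimal theories is not decided here.

\smallskip
In Section \ref{Sec_prelim} we attach to a shift an ordered set of classes. In Section \ref{Sec_tight} we prove that in a small theory one can arrange that any finite set of classes is met without meeting others. Section \ref{Sec_Borel} uses this to build a canonical model for each countable linear order, removes the parameters, and proves Theorem \ref{Thm_main}. Theorems \ref{Thm_Skolem} and \ref{Thm_Martin} are proved in Sections \ref{Sec_Skolem} and \ref{Sec_Martin}.

\section{Preliminaries}\label{Sec_prelim}

We work in a monster model $\Mon$ of $T$. Tuples are finite, and models are elementary submodels of $\Mon$. The theory $T$ is \emph{small} if it has countably many complete types over $\emptyset$. In that case, for finite $A$, a prime model over $A$ exists and isolated points are dense in every closed subset of $S_x(A)$. The theory is \emph{Borel complete} if isomorphism of countable structures in any countable language is Borel reducible to isomorphism of its countable models. By \cite{FS}, it suffices to reduce isomorphism of countable linear orders.

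\subsection{Rays}

\begin{Definition}
A \emph{proximity} on a linear order $(D,<)$ is a reflexive symmetric relation $R$ such that $R(x,y)$ and $x\leqslant x'\leqslant y'\leqslant y$ imply $R(x',y')$.

A \emph{ray} is a definable linear order $(D,<)$ with a least element $o$, together with a definable proximity $R$, such that the sets
\[C_0=\{o\},\qquad C_{n+1}=\{y\mid R(x,y)\text{ for some }x\in C_n\}\]
strictly increase.
\end{Definition}

Each $C_n$ is an initial part of $D$, and any two points of $C_{n+1}\smallsetminus C_n$ are $R$-related.

A shift $S_a$ gives a ray. Restrict the order to $[a,+\infty)$, and for $x\leqslant y$ let $R(x,y)$ mean that $y\in S_t$ for some $t\in[a,x]$. By induction, $C_n=S_a^n$ for $n\geqslant1$.

For the rest of this section, fix a ray and absorb its parameters into the language. Put $\mathcal C=\bigcup_nC_n$. Let $\Pi$ be the set of all $a\in D\smallsetminus\mathcal C$ such that every formula of $\tp(a)$ has a solution in $\mathcal C$. This set is nonempty and type-definable. A $0$-definable property of all elements of $\mathcal C$ holds throughout $\Pi$; we call this \emph{transfer}.

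Say that $x\in X\subseteq D$ is an \emph{almost minimum} of $X$ if $R(x',x)$ holds for all $x'\in X$ with $x'\leqslant x$. Almost maxima are defined dually. Any two almost minima of $X$ are $R$-related. The set $\Pi$ and almost minima are versions of the $\mathcal C$-types and $\mathcal S$-minimal elements of \cite[Section 6]{MT1}.

\begin{Lemma}\label{Lem_min}
\begin{enumerate}[(a)]
\item $\mathcal C\cup\Pi$ is an initial part of $D$.
\item Let $a\in\mathcal C\cup\Pi$ and let $X\subseteq D$ be definable. If $X$ has a point $\leqslant a$, then it has an almost minimum $\leqslant a$. If $\emptyset\neq X\subseteq[o,a]$, then $X$ has an almost maximum.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) Suppose $b\leqslant a\in\Pi$ and $\models\phi(b)$. Then $(\exists y\leqslant x)\,\phi(y)$ has a solution in $\mathcal C$, and hence so does $\phi$.

(b) For $a\in\mathcal C$, use the first, respectively the last, of the sets $C_0,C_1\smallsetminus C_0,\dots$ that meets $X$. For each definable family of sets $X$, the assertion is a $0$-definable property of $a$, so it transfers to $\Pi$.
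\end{proof}

\subsection{Classes}

Let $\mathcal E$ be the set of all $0$-definable proximities $E\supseteq R$ that relate no point of $\mathcal C$ to a point outside $\mathcal C$. It is closed under finite unions and under $E\mapsto E\circ E$. If $a\in\Pi$ and $E(a,b)$ with $E\in\mathcal E$, then $b\in\Pi$, by the argument for Lemma \ref{Lem_min}(a). Thus $\bigcup\mathcal E$ induces a convex equivalence relation $\approx$ on $\Pi$.

A \emph{class} will always be a $\approx$-class, and $[a]$ is the class of $a$. We write $a\ll b$ if $[a]<[b]$; this is a type-definable condition. For a model $M$, let $\Lambda(M)$ be the ordered set of classes that meet $M$.

\begin{Lemma}\label{Lem_dense}
Every class contains two points that are not $R$-related. If $M$ is $\aleph_0$-saturated, then $\Lambda(M)$ is a dense order without endpoints.
\end{Lemma}
\begin{proof}
Let $E\in\mathcal E$ and $a\in\mathcal C$. The initial part $[o,a]\cup E(a,D)$ is definable and contained in $\mathcal C$, so it is contained in some $C_n$. Hence one of its points is $R$-related to a point $x$ above it. Then $x>a$, $(E\circ E)(a,x)$ and $\lnot E(a,x)$.

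By transfer, such an $x$ exists also for $a\in\Pi$. This proves the first assertion. By compactness, it also gives a class above any class and a class between any two classes. Finally, for $a\in\Pi$ the type $\mathcal C<x\ll a$ is finitely satisfiable in $\mathcal C$.
\end{proof}

\begin{Lemma}\label{Lem_pair}
If a $0$-definable binary relation holds of some pair from $\Pi$, then it holds of some pair contained in one class.
\end{Lemma}
\begin{proof}
Let $\models\psi(a,b)$ with $a,b\in\Pi$. We may assume that $\psi(x,y)$ implies $x\leqslant y$. Define a symmetric relation $E$ by declaring, for $x\leqslant y$,
\[E(x,y)\iff\forall x'y'\,\big(x\leqslant x'\leqslant y'\leqslant y\land\psi(x',y')\to R(y',y)\big).\]
This is a proximity containing $R$. For each $n$, the formula $(\exists x'\notin C_n)\,\psi(x',y')$ holds of $b$, and hence of some $y'\in\mathcal C$. So no point of $C_n$ is $E$-related to a point outside $\mathcal C$. Therefore $E\in\mathcal E$.

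Let $b'\leqslant b$ be an almost minimum of $\{y\mid(\exists x\geqslant a)\,\psi(x,y)\}$, with witness $a'$. Then $E(a,b')$ and $a\leqslant a'\leqslant b'$. So $(a',b')$ is the required pair.
\end{proof}

\begin{Definition}
For a tuple $u$, let $\cl(u)$ be the set of classes that contain a nonempty $u$-definable set.
\end{Definition}

If a $u$-definable set has an almost minimum in a class $w$, then $w\in\cl(u)$, since all its almost minima lie in $w$.

\begin{Lemma}[$T$ small]\label{Lem_cl}
\begin{enumerate}[(a)]
\item If a model $N$ contains $u$, then $\cl(u)\subseteq\Lambda(N)$. If $N$ is prime over $u$, then $\cl(u)=\Lambda(N)$, and so $\cl(v)\subseteq\cl(u)$ for all tuples $v$ from $N$.
\item $\cl(u)$ has no infinite densely ordered subset.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) The first assertion is clear. Suppose that $e\in\Pi$ has an isolated type over $u$. The locus of this type has an almost minimum. As its points are conjugate over $u$, each of them is an almost minimum. So $[e]\in\cl(u)$.

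(b) Otherwise there are nonempty $u$-definable sets $X_r\subseteq D$, for $r\in\mathbb Q$, with $X_r<X_s$ whenever $r<s$. The irrational cuts then give $2^{\aleph_0}$ types over $u$.
\end{proof}

\section{Tight tuples}\label{Sec_tight}

In this section $T$ is small. Let $\Sigma_n(x_1,\dots,x_n)$ be the partial type saying that $x_1\ll\dots\ll x_n$ are in $\Pi$.

\begin{Definition}
Let $W=\{w_1<\dots<w_n\}$ be a finite set of classes.
\begin{enumerate}[(a)]
\item A tuple $u$ is \emph{tight over $W$} if it has coordinates $a_i\in w_i$, $1\leqslant i\leqslant n$, such that $\tp(u)$ is isolated among the complete types containing $\Sigma_n$ in the corresponding variables.
\item The \emph{slots} of $W$ are the $n+1$ open intervals into which $W$ cuts the order of all classes. A slot is \emph{inner} if it lies between two members of $W$.
\item A slot is \emph{free over $u$} if every $u$-definable subset of $D$ that meets one of its classes meets all of them.
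\item The ray is \emph{uniform} if, whenever $u$ is tight over $W$, all slots of $W$ are free over $u$.
\end{enumerate}
\end{Definition}

The empty tuple is tight over $\emptyset$. If $u$ is tight over $W$, then so is $\bar a=(a_1,\dots,a_n)$, the type $\tp(u/\bar a)$ is isolated, and $\cl(u)=\cl(\bar a)$. If in addition $\tp(v/u)$ is isolated, then $uv$ is tight over $W$. A slot that is free over $u$ is disjoint from $\cl(u)$. So for a uniform ray, $\cl(u)=W$ whenever $u$ is tight over $W$.

\begin{Lemma}\label{Lem_realize}
Let $v$ be tight over $V$ and let $u$ be a subtuple of $v$. If a model $N$ contains $u$ and $V\subseteq\Lambda(N)$, then $N$ contains some $v'\equiv v\,(u)$ that is tight over $V$.
\end{Lemma}
\begin{proof}
Let $\phi$ isolate $\tp(v)$ relative to $\Sigma_n$. Choose $b_i\in N$ and $E\in\mathcal E$ with $E(a_i,b_i)$ for all $i$. Consider the formula over $N$ that asserts $\phi$, asserts $\bigwedge_iE(x_i,b_i)$, and says that the appropriate subtuple equals $u$. It is satisfied by $v$, and any solution in $N$ is as required.
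\end{proof}

\begin{Lemma}\label{Lem_slot}
Let $u$ be tight over $W$, and let the slot $s$ be free over $u$. Then there is a type $q\in S(u)$ whose realizations lie in $\bigcup s$, such that:
\begin{enumerate}[(a)]
\item $q$ is realized in every class of $s$;
\item $ue$ is tight over $W\cup\{[e]\}$ whenever $e\models q$;
\item some formula of $q$ isolates $q$ within $\bigcup s$.
\end{enumerate}
In particular, any two classes of $s$ are conjugate over $u$.
\end{Lemma}
\begin{proof}
Let $\phi(y)$ isolate $\tp(u)$ relative to $\Sigma_n$. Consider the complete types in $(y,z)$ that contain $\phi(y)$ and $\Sigma_{n+1}$, with $z$ in the position of $s$. They form a nonempty closed set. Choose an isolated point of it, isolated by a formula $\psi(y,z)$ that implies $\phi(y)$.

This type restricts to $\tp(u)$. So $\psi(u,D)$ meets a class of $s$, and therefore meets all of them. Its points in $\bigcup s$ realize a single type $q$ over $u$, which is as required.
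\end{proof}

\begin{Lemma}\label{Lem_trans}
Assume that all slots are free over every tuple that is tight over fewer than $n$ classes. Let $u$ be tight over $W$, and let $V,V'\supseteq W$ be sets of at most $n$ classes. Then every order isomorphism $V\to V'$ that fixes $W$ is induced by an element of $\Aut(\Mon/u)$.
\end{Lemma}
\begin{proof}
We use induction on $|V\smallsetminus W|$. Let $w\in V\smallsetminus W$ have image $w'$. Take $q$ from Lemma \ref{Lem_slot} for their common slot, and take realizations $e\in w$ and $e'\in w'$. Move $e$ to $e'$ by an automorphism over $u$, and apply the induction hypothesis to $ue'$.
\end{proof}

We need the following result of Tanovi\'c.

\begin{Fact}[{\cite[Lemma 1.5 and Corollary 2.4]{Tan}}]\label{Fact_Tan}
Suppose that $T$ is small and defines an infinite discrete linear order. After naming finitely many parameters, there is a $0$-definable linear order $(D,<)$ with an initial part $C$ of order type $\omega$, such that:
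\begin{enumerate}[(a)]
\item exactly one non-algebraic complete type $p$ is finitely satisfiable in $C$;
\item for each $n$, all increasing $n$-tuples of realizations of $p$ with infinitely many points of $D$ between consecutive terms have the same type.
\end{enumerate}
\end{Fact}

\begin{Proposition}\label{Prop_uniform}
A small theory with a definable shift has a uniform ray.
\end{Proposition}
\begin{proof}
\emph{Case 1. Some infinite discrete linear order is definable.}

Take $(D,<)$ from Fact \ref{Fact_Tan}, and let $R(x,y)$ say that no point lies strictly between $x$ and $y$. This is a ray with $\mathcal C=C$ and $\Pi=p(\Mon)$. Points in different classes are infinitely far apart, so each $\Sigma_n$ is complete. Hence, for $\bar a\models\Sigma_n$, all points of a given slot have the same type over $\bar a$.

Let $u=\bar ab$ be tight, and let $\chi(\bar a,y)$ isolate $\tp(b/\bar a)$. It suffices to show that $\psi(\bar a,b,D)\cap\Pi$ is $\bar a$-invariant for every formula $\psi$. Let $Y$ be the set of $z\in D$ for which $\chi(\bar a,y)$ does not decide $\psi(\bar a,y,z)$. It is $\bar a$-definable. Suppose that it meets $\Pi$. Then it has an almost minimum, and so, for this $R$, a least element $z$. But $z\in\dcl(\bar a)$, so $\chi(\bar a,y)$ does decide $\psi(\bar a,y,z)$. Thus $Y\cap\Pi=\emptyset$, as required.

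\smallskip
\emph{Case 2. No infinite discrete linear order is definable.}

We show that every ray is uniform. First we prove:
\begin{enumerate}[(1)]
\item If a $u$-definable set $X\subseteq D$ meets a class $v$ and misses a class $w$, then $\cl(u)$ meets the closed interval with endpoints $v$ and $w$.
\end{enumerate}
Call a convex component of $D\smallsetminus X$ a \emph{gap} if it contains two points that are not $R$-related. The gaps form a $u$-definable linear order. By Lemma \ref{Lem_dense}, $w$ is contained in a gap $\gamma$.

Consider a nonempty definable set of gaps preceding $\gamma$, and let $x$ be an almost minimum of its union. A member lying entirely below $x$ would consist of points $R$-related to $x$, and hence to each other. So the gap containing $x$ is the least member. Dually, there is a greatest member. Thus the gaps preceding $\gamma$ form a discrete order, which must be finite. It follows that $\gamma$ is $u$-definable.

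If $v<w$, then $\gamma$ has an almost minimum in a class from $[v,w]$. If $w<v$, then $\{x\in X\mid \gamma<x\}$ has an almost minimum in a class from $[w,v]$. This proves (1).

By (1), a slot disjoint from $\cl(u)$ is free over $u$. So it suffices to prove the following by induction on $n$.
\begin{enumerate}[(2)]
\item If $\bar a=(a_1,\dots,a_n)$ is tight over $W=\{[a_1]<\dots<[a_n]\}$, then $\cl(\bar a)=W$.
\end{enumerate}
Let $X(\bar a)$ be a nonempty $\bar a$-definable set contained in a class, and let $\phi$ isolate $\tp(\bar a)$ relative to $\Sigma_n$.

For $n=0$ there is no such set, because a $0$-definable set that meets $\Pi$ also meets $\mathcal C$. For $n=1$, apply Lemma \ref{Lem_pair} to $\phi(x)\land y\in X(x)$. We obtain $a'\equiv a_1$ such that $X(a')$ meets $[a']$. Hence $X(a_1)\subseteq[a_1]$.

Now let $n\geqslant2$, and suppose that the class containing $X(\bar a)$ lies in a slot $s$ of $W$. By the induction hypothesis and Lemma \ref{Lem_trans}, all $n$-element sets of classes are conjugate.

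Suppose first that $s$ is inner, between $[a_i]$ and $[a_{i+1}]$. Let $N$ be prime over $\bar a$, and let $[a_i]\leqslant w<w'\leqslant[a_{i+1}]$ be classes in $\Lambda(N)$. Form $W'$ from $W$ by replacing $[a_i],[a_{i+1}]$ with $w,w'$. Some conjugate $\bar a'$ of $\bar a$ is tight over $W'$, and by Lemma \ref{Lem_realize} we may take it in $N$. Then $N$ meets $X(\bar a')$, which lies in a class strictly between $w$ and $w'$. So $\Lambda(N)=\cl(\bar a)$ has a densely ordered interval, contradicting Lemma \ref{Lem_cl}(b). Arguments of this form occur in \cite{ABZ} and \cite[Section 6]{MT1}.

Therefore inner slots are free over all tuples that are tight over $n$ classes. It follows that all $(n+1)$-element sets of classes are conjugate. Indeed, given two such sets, first match them with their second elements omitted. Since $n\geqslant 2$, the second elements now lie in the same inner slot, and Lemma \ref{Lem_slot} matches them.

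Consequently, for every class $w$ in $s$ there is $\bar a'\equiv\bar a$, tight over $W$, with $X(\bar a')\subseteq w$. For $E\in\mathcal E$ define
\[Y_E=\Big\{y\ \Big|\ \exists\bar x\,\exists y'\,\Big(\phi(\bar x)\land\bigwedge_iE(x_i,a_i)\land y'\in X(\bar x)\land E(y,y')\Big)\Big\}.\]
Every witness $\bar x$ realizes $\tp(\bar a)$ and is tight over $W$, so $Y_E\subseteq\bigcup s$. Thus the type-definable set $\bigcup s$ is the directed union of the definable sets $Y_E$. By compactness it is definable, so it has an almost minimum. This is impossible, because $s$ has no least class.
\end{proof}

\section{Borel completeness}\label{Sec_Borel}

In this section $T$ is small, and we fix a uniform ray defined over a tuple $c$. The notions of the preceding sections refer to the expansion of $T$ by $c$.

\subsection{Tight models}

Call a countable model $M$ \emph{tight} if each of its tuples is a subtuple of a tight tuple from $M$.

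\begin{Lemma}\label{Lem_unique}
If $M$ and $M'$ are tight and $\Lambda(M)\cong\Lambda(M')$, then $(M,c)\cong(M',c)$.
\end{Lemma}
\begin{proof}
Let $f:\Lambda(M)\to\Lambda(M')$ be an isomorphism. Consider the pairs $u\equiv u'$, from $M$ and $M'$ respectively, such that $u$ is tight over some $W$ and $u'$ is tight over $f(W)$. The pair of empty tuples is one of them. We show that they form a back-and-forth system.

Given such a pair and $m\in M$, choose a tuple $v\supseteq um$ from $M$ that is tight over some $V$. Then $W=\cl(u)\subseteq\cl(v)=V$. Move $u$ to $u'$ by an automorphism of $\Mon$. By Lemma \ref{Lem_trans}, we can then move the image of $V$ to $f(V)$ while fixing $u'$. The resulting conjugate of $v$ extends $u'$ and is tight over $f(V)$. By Lemma \ref{Lem_realize}, there is such a conjugate in $M'$. The other direction is symmetric.
\end{proof}

\begin{Lemma}\label{Lem_exist}
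There is a Borel map $J\mapsto M_J$ from countable linear orders to tight models such that $\Lambda(M_J)\cong J$.
\end{Lemma}
\begin{proof}
Fix a countable saturated model $U\ni c$. By Lemma \ref{Lem_dense}, we can embed $J$ in $\Lambda(U)$ in a Borel way. Build an increasing chain of tight tuples from $U$, starting with the empty tuple and alternating two kinds of step.

In the first kind, add a point from the next class of $J$ that is not yet represented, using Lemmas \ref{Lem_slot} and \ref{Lem_realize}. In the second kind, add a solution of the next consistent formula over the current tuple, choosing one whose type over that tuple is isolated.

With the usual bookkeeping, the union $M_J$ is a tight model. Since $\cl(u)=W$ for $u$ tight over $W$, we have $\Lambda(M_J)=J$. If we always take the first suitable element in a fixed enumeration of $U$, the construction is Borel.
\end{proof}

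Thus $(M_I,c)\cong(M_J,c)$ if and only if $I\cong J$. An isomorphism $M_I\to M_J$ need not fix $c$, and we deal with this next.

\subsection{Removing the parameters}

A \emph{block} of a linear order is a maximal set in which any two points have only finitely many points between them.

\begin{Proposition}\label{Prop_param}
Let $J$ have no maximum and only finite blocks, and let $I$ be infinite. If $M_I$ and $M_J$ are isomorphic as models of $T$, then some infinite convex subset of $J$ is isomorphic or anti-isomorphic to a convex subset of $I$.
\end{Proposition}
\begin{proof}
Put $M=M_J$, identify $J$ with $\Lambda(M)$, and let $c'\in M$ be the image of $c$ under an isomorphism $M_I\to M$. The conjugate ray defined over $c'$ is uniform; we mark its notions with primes. The model $M$ is tight for this ray too, and we identify $I$ with $\Lambda'(M)$. In particular, $\cl'(u)$ is finite for every tuple $u$ from $M$. All tight tuples below contain $c$ and $c'$.

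\smallskip
\emph{Step 1. Finding a class of $J$ that produces a new class of $I$.}

Choose $u$ in $M$ that is tight over a set $W$. By Lemmas \ref{Lem_slot} and \ref{Lem_realize}, we may assume that $W$ is a union of blocks of $J$. Since $I$ is infinite, some $u^*\supseteq u$ in $M$, tight over a set $W^*$, satisfies $|\cl'(u^*)|>|\cl'(u)|$.

Extend $u$ inside $M$ by one point from each class of $W^*\smallsetminus W$, in increasing order, using Lemmas \ref{Lem_slot} and \ref{Lem_realize}. By the choice of $W$, each slot that is used contains infinitely many classes of $J$. Let $u^{**}$ be the final tuple. By Lemma \ref{Lem_realize}, a prime model over $u^{**}$ contains a conjugate of $u^*$ over $u$. So Lemma \ref{Lem_cl}(a) gives $|\cl'(u^{**})|>|\cl'(u)|$.

Hence $\cl'$ grows at some step. We obtain a tight tuple $v$ in $M$, a slot $s$ with $s\cap J$ infinite, a type $q\in S(v)$ as in Lemma \ref{Lem_slot}, and $e\models q$ in $M$, such that $\cl'(ve)\neq\cl'(v)$. Let $\psi(z)\in q$ isolate $q$ within $\bigcup s$. Let $X(e)$ be a nonempty $ve$-definable set contained in a primed class outside $\cl'(v)$.

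There are numbers $r\leqslant k$ such that, for all $z\models q$, the set $\cl'(vz)$ has $k$ elements and $X(z)$ lies in the $r$-th of them. Call this primed class $t(z)$.

\smallskip
\emph{Step 2. The class $t(z)$ depends only on $[z]$.}

Let $e_1,e_2\models q$, and suppose that $E(e_1,e_2)$ for some $E\in\mathcal E$. The set
\[Y=\bigcup\{X(z)\mid\ \models\psi(z)\land E(e_1,z)\}\subseteq\Pi'\]
is $ve_1$-definable. So a prime model $N$ over $ve_1$ contains an almost minimum $y$ of $Y$ and a corresponding witness $z$. By Lemma \ref{Lem_cl}(a), $\cl'(vz)\subseteq\cl'(ve_1)$. Both sets have $k$ elements, so they are equal and $t(z)=t(e_1)$.

Thus $t(e_1)$ is the least primed class that meets $Y$, and so $t(e_1)\leqslant t(e_2)$. By symmetry, $t(e_1)=t(e_2)$. From now on we regard $t$ as a map on $s$. It commutes with $\Aut(\Mon/v)$.

\smallskip
\emph{Step 3. The map $t$ is strictly monotone.}

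By Lemma \ref{Lem_trans}, $\Aut(\Mon/v)$ is transitive on increasing pairs from $s$. So $t$ is strictly monotone or constant. Suppose that it is constant. By compactness, there are $\theta\in q$ and $E'\in\mathcal E'$ such that any two points of $\bigcup\{X(z)\mid\ \models\theta(z)\}$ are $E'$-related. This set is $v$-definable and contained in $t(e)$. So $t(e)\in\cl'(v)$, a contradiction.

\smallskip
\emph{Step 4. The map $t$ sends $s\cap J$ onto a convex subset of $I$.}

By Lemma \ref{Lem_realize}, each class in $s\cap J$ contains a realization of $q$ from $M$. Hence $t(s\cap J)\subseteq I$. Let $e_1\ll e_2$ be realizations of $q$ in $M$, and put
\[Y=\bigcup\{X(z)\mid\ \models\psi(z)\land e_1\leqslant z\leqslant e_2\}.\]
The set $Y$ meets infinitely many primed classes, all in the range of $t$. It is definable over a tuple from $M$ that is tight for the primed ray. By uniformity, it meets every class of some primed slot. So there is a pair from $s$ such that all primed classes between its $t$-images are in the range of $t$. By transitivity on pairs, this is true of every pair. Thus the range of $t$ is convex.

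Let $i\in I$ lie strictly between $t(e_1)$ and $t(e_2)$, and pick $y\in i\cap M$. For a suitable $E'\in\mathcal E'$, the formula
\[\psi(z)\land e_1\leqslant z\leqslant e_2\land(\exists y'\in X(z))\,E'(y,y')\]
is consistent. Any solution $z\in M$ satisfies $[z]\in s\cap J$ and $t(z)=i$. This completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{Thm_main}}

We use orders in which every infinite interval remembers the input. The construction is a variant of the coding in \cite{FS}; compare the use of tails in \cite{RS}.

\begin{Lemma}\label{Lem_code}
There is a Borel map $A\mapsto J(A)$ on countable linear orders, preserving isomorphism, with the following properties.
\begin{enumerate}[(a)]
\item $J(A)$ is infinite, has no maximum, and has only finite blocks.
\item If an infinite convex subset of $J(B)$ is isomorphic or anti-isomorphic to a convex subset of $J(A)$, then $A\cong B$.
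\end{enumerate}
\end{Lemma}
\begin{proof}
Let $A^+$ be $A$ with new endpoints $l<A<r$, and order $\mathbb Q\times A^+$ lexicographically. Let $Q(A)$ be the set of nonempty finite sequences from $\mathbb Q\times A^+$. Order it lexicographically, with each sequence preceding its extensions. Then $Q(A)$ has no maximum.

Between any two sequences $\sigma<\tau$ lie all proper extensions of some sequence. If $\tau$ does not extend $\sigma$, take $\sigma$ itself. If $\tau$ extends $\sigma^\frown(q,x)$, take $\sigma^\frown(q-1,l)$. In particular, $Q(A)$ is dense.

To form $J(A)$, replace each sequence of length $n$ with last entry $(q,x)$ by $3n$, $3n+1$ or $3n+2$ consecutive points, according as $x=l$, $x\in A$ or $x=r$. These finite sets are the blocks of $J(A)$, so (a) holds.

An infinite convex subset of $J(B)$ contains in its interior the blocks $\sigma^\frown(0,l)$ and $\sigma^\frown(0,r)$, for some $\sigma$. They have sizes $3n$ and $3n+2$ for some $n$, and no block of either size lies between them. The blocks of size $3n+1$ between them are ordered like $B$.

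Let $\beta$ and $\beta'$ be the images in $J(A)$ of these two blocks. Then $\beta$ has the form $\tau^\frown(q,l)$. Every sequence of length $n$ below $\beta$ is also below $\tau^\frown(q',l)$ for some $q'<q$. Hence $\beta'$ is not below $\beta$. So the map preserves order, and $\beta'=\tau^\frown(q,r)$. The blocks of size $3n+1$ between $\beta$ and $\beta'$ are ordered like $A$. Therefore $A\cong B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_main}]
If $T$ is not small, then $I(T,\aleph_0)=2^{\aleph_0}$. So assume that $T$ is small, and choose a uniform ray by Proposition \ref{Prop_uniform}. Consider the Borel map $A\mapsto M_{J(A)}$, with values regarded as models of $T$.

If $A\cong B$, then $M_{J(A)}\cong M_{J(B)}$ by Lemma \ref{Lem_unique}. The converse follows from Proposition \ref{Prop_param} and Lemma \ref{Lem_code}. So $T$ is Borel complete, and in particular $I(T,\aleph_0)=2^{\aleph_0}$.
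\end{proof}

\section{Theories with Skolem functions}\label{Sec_Skolem}

In this section we prove Theorem \ref{Thm_Skolem}. We adapt Gaifman's iterated extensions by minimal types \cite{Gai}. In our setting the standard part of the order need not be an elementary substructure, so we must also recognize inside the model the cut on which the iteration takes place.

\begin{proof}[Proof of Theorem \ref{Thm_Skolem}]
Let $(D,<)$ be the given order. It has a $0$-definable point. After possibly reversing the order and passing to a final part, we may assume that $D$ has an initial part of order type $\omega$, which we identify with $\omega$. Let $K$ be the structure on $\omega$ that has a relation for the trace of each formula of $T$ without parameters. Every element of $K$ is $0$-definable, and taking minima gives Skolem functions for $K$.

\smallskip
\emph{Step 1. An ultrafilter.}

Let $X\subseteq\omega$ be infinite and $K$-definable, and let $\phi(\bar y,x)$ be a formula of $K$. We claim that $X$ has an infinite definable subset $X_\phi$ on which each $\phi(\bar m,x)$ is eventually constant.

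Order the tuples $\bar y$ first by their maximum and then lexicographically. Each $x$ gives a truth pattern of $\phi(\bar y,x)$ on the tuples with maximum $\leqslant n$. Let $X_n$ consist of those $x\in X$ that give the lexicographically least pattern occurring infinitely often in $X$. The sets $X_n$ are infinite, decreasing and uniformly definable. So we can take $X_\phi=\{\min(X_n\smallsetminus[0,n])\mid n\in\omega\}$.

Treating all formulae in turn, we get a nonprincipal ultrafilter $\mathcal U$ on the $K$-definable sets that contains such a set $X_\phi$ for every $\phi$. Write $\mathcal Ux\,\phi(\bar y,x)$ for ``$\phi(\bar y,K)\in\mathcal U$''. This is a $K$-definable condition on $\bar y$.

Let $J$ be a countable linear order without maximum. Prescribe the type of a sequence $(a_j\mid j\in J)$ by the rule
\[\phi(a_{j_1},\dots,a_{j_n})\iff\mathcal Ux_1\dots\mathcal Ux_n\,\phi(x_1,\dots,x_n)\qquad(j_1<\dots<j_n).\]
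Applied to formulae of $K$, this rule gives an elementary extension $K_J$ of $K$ generated by the sequence. Applied to formulae of $T$, it gives a model $M_J\models T$ generated by the sequence. The map $J\mapsto M_J$ is Borel and preserves isomorphism. By Lemma \ref{Lem_code}, it suffices to recover $J$ from $M_J$.

\smallskip
\emph{Step 2. The structure $K_J$ determines $J$.}

Write $u\preceq v$ if $u\leqslant h(v)$ for some nondecreasing $K$-definable function $h$. Then $a_i\preceq a_j$ if and only if $i\leqslant j$. Let $u\in K_J\smallsetminus\omega$, and write $u=g(\bar a,a_j)$, where $g$ is $K$-definable, the indices of $\bar a$ are below $j$, and $\bar a$ is as short as possible. We show that $u\preceq a_j\preceq u$.

Let $X=X_\phi$, where $\phi$ is $g(\bar y,x)=z$. For each $\bar y$, the function $g(\bar y,\cdot)$ is either eventually constant on $X$ or finite-to-one on $X$. Call $\bar y$ \emph{good} in the second case; this is a definable condition. By minimality, $\bar a$ is good.

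Let $h(m)$ be the largest among all values $g(\bar y,x)$ with $\bar y,x\leqslant m$ and all $x\in X$ such that $g(\bar y,x)\leqslant m$ for some good $\bar y\leqslant m$. Then $u\leqslant h(a_j)$ and $a_j\leqslant h(\max(\bar a,u))$. Since $h(a_i)<a_j$ for $i<j$, we get $a_j\leqslant h(u)$. Thus the linear order associated with $(K_J\smallsetminus\omega,\preceq)$ is $J$.

\smallskip
\emph{Step 3. The structure $K_J$ is an initial part of $D(M_J)$.}

For each formula $\phi(\bar x)$ of $K$ there is a formula $\phi^*(\bar x,\bar z)$ of $T$ such that, for all $\bar m$ from $\omega$,
\[K\models\phi(\bar m)\iff\mathcal U\bar z\,\phi^*(\bar m,\bar z).\]
This is proved by induction. For $\exists y\,\phi$ use $\mathcal Uz\,\mathcal U\bar z\,(\exists y\leqslant z)\,\phi^*$, noting that finite disjunctions commute with $\mathcal U$. Taking least witnesses below $z$, we see that for each $K$-definable function $g$ there is a $0$-definable function $t$ of $T$ such that $\mathcal U\bar z\,(t(\bar m,\bar z)=g(\bar m))$ for all $\bar m$.

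Send $g(\bar a)$ to $t(\bar a,\bar a')$, where $\bar a'$ is any increasing tuple of later members of the sequence. The value does not depend on $\bar a'$. This defines an embedding of $K_J$ in $D(M_J)$, where the latter carries the relations defined by formulae of $T$.

Its image is $C=\bigcup_j[0,a_j]$. Indeed, $g(\bar a)$ is below every later $a_j$. Conversely, if $t(\bar a)\leqslant a_j$, then truncating $t$ at the variable corresponding to $a_j$ gives a $K$-definable function with the same value.

\smallskip
\emph{Step 4. The model $M_J$ determines $C$.}

We claim that $C=\{u\in D(M_J)\mid\dcl([0,u])\neq M_J\}$. If $u\notin C$, then $[0,u]$ contains the generating sequence.

Suppose that $u\leqslant a_j$, and choose $j'>j$. By Step 2, every element of $[0,u]$ has the form $g(\bar a)$ with all indices $\leqslant j$. In Step 3 we may take the indices of $\bar a'$ above $j'$. So $[0,u]\subseteq\dcl(a_i\mid i\neq j')$. This definable closure omits $a_{j'}$, because for fixed $\bar m$ at most one $y$ satisfies $\mathcal U\bar z\,(y=t(\bar m,\bar z))$. The claim follows.

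Therefore $M_J$ determines $K_J$, and hence $J$.
\end{proof}

\section{A counterexample to Martin's conjecture}\label{Sec_Martin}

We first construct a many-sorted counterexample. It has types $Q_0,Q_1,\dots$ such that realizing $Q_{k+1}$ forces $Q_k$ to be realized, which keeps the number of models countable. In some models each $Q_k$ has exactly one realization, and these realizations determine an increasing sequence in a dense order. No sentence of $L_1(T)$ can tell whether that sequence is bounded.

We then make the example weakly o-minimal. For this we use a fibred form of the tree construction of Herwig et al.\ \cite{Her}, as developed in \cite[Section 7]{MT1}.

\begin{Definition}
Let $\Gamma$ be a nonempty linear order. A \emph{$\Gamma$-space} is a nonempty linear order $X$ with a symmetric function $\ell:X^2\to\Gamma\cup\{\infty\}$ such that $\ell(x,y)=\infty$ exactly when $x=y$, and
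\[\ell(x,z)=\min(\ell(x,y),\ell(y,z))\quad\text{whenever }x\leqslant y\leqslant z.\]
For $b\in X$ and $l\in\Gamma$, the equivalence relation $\ell(x,y)>l$ divides the convex set $\{x\mid\ell(x,b)\geqslant l\}$ into convex pieces, the \emph{cones at $(b,l)$}. The space is \emph{dense} if the cones at each $(b,l)$ form a dense order without endpoints.
\end{Definition}

\begin{Remark}\label{Rem_cone}
Let $A\subseteq X$ and $x\notin A$, and suppose that $b\in A$ maximizes $l=\ell(x,b)$. Then $x$ lies in a cone at $(b,l)$ that is disjoint from $A$. For every point $x'$ of such a cone, $\ell(x',b')=\min(l,\ell(b,b'))$ for all $b'\in A$. The position of $x'$ relative to $A$ is determined by the position of its cone among the cones at $(b,l)$ that meet $A$.
\end{Remark}

\subsection{The many-sorted theory}

The theory $T_0$ has sorts $\Gamma$, $Z$ and $X_k$ for $k\in\omega$. It has maps $\pi:X_{k+1}\to X_k$ and $\zeta:X_k\to Z$, and constants $c_n\in\Gamma$ and $b_{k,n}\in X_k$. Say that $z\in Z$ is \emph{allowed for} $a\in X_k$ if $z>\zeta(a)$ or $z=\zeta(a)=0$. The axioms are as follows.
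\begin{enumerate}[(A1)]
\item $\Gamma$ is a dense order without endpoints. $Z$ is a dense order with least element $0$ and no maximum.
\item Each $X_k$ is a $\Gamma$-space, and $\ell(\pi x,\pi y)\geqslant\ell(x,y)$.
\item For $x\in X_{k+1}$, the point $\zeta(x)$ is allowed for $\pi x$.
\item Let $b\in X_k$, $l\in\Gamma$ and $z\in Z$. Let $a\in X_{k-1}$ be such that $\ell(a,\pi b)\geqslant l$ and $z$ is allowed for $a$. Then between any two cones at $(b,l)$, and on either side of any such cone, there is a cone at $(b,l)$ containing a point $x$ with $\pi x=a$ and $\zeta(x)=z$. For $k=0$, omit all reference to $a$.
\item $\pi b_{k+1,n}=b_{k,n}$ and $\zeta(b_{k,n})=0$. For $n<m$ we have $c_n<c_m$, $b_{k,n}<b_{k,m}$ and $\ell(b_{k,n},b_{k,m})=c_n$.
\end{enumerate}
In a model of $T_0$, put
\[P=\{l\in\Gamma\mid l>c_n\text{ for all }n\},\qquad Q_k=\{x\in X_k\mid\ell(x,b_{k,n})\geqslant c_n\text{ for all }n\}.\]
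Then $\pi(Q_{k+1})\subseteq Q_k$, and $\ell(x,y)\in P$ for distinct $x,y\in Q_k$. If $x\in Q_k$, then $b_{k,n}<x$ and $\ell(x,b_{k,n})=c_n$ for all $n$. If $x\notin Q_k$, then $\ell(x,b_{k,n})$ is eventually constant in $n$.

\begin{Lemma}\label{Lem_models}
For every sequence $0<d_0<d_1<\dots$ of rationals, there is a countable model of $T_0$ with $Z=\mathbb Q^{\geqslant0}$, $P=\emptyset$, $Q_k=\{a_k\}$ and $\zeta(a_k)=d_k$ for all $k$.
\end{Lemma}
\begin{proof}
Let $\Gamma=\mathbb Q$ and $c_n=n$. Fix a transcendental real $\theta$, and let $V_k\subseteq\mathbb R$ be the rational span of $1,\theta,\dots,\theta^k$. Let $X_k$ consist of the finitely supported functions $\mathbb Q\to V_k$. Let $\ell(x,y)$ be the least point at which $x$ and $y$ differ, and order $X_k$ by the values at that point.

Let $\pi$ be induced by the projection $V_{k+1}\to V_k$ that kills $\theta^{k+1}$. Let $a_k$ be the zero function, and let $b_{k,n}$ have value $-1$ at $n$ and $0$ elsewhere. Then $P=\emptyset$ and $Q_k=\{a_k\}$.

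Define $\zeta$ by recursion on $k$, first prescribing its values at $a_k$ and the $b_{k,n}$. The cones at $(b,l)$ correspond to the elements of $V_k$, and the fibres of each projection are dense. So for each instance of (A4), infinitely many suitable cones contain a point over $a$. Only finitely many of these cones contain a prescribed point. We can therefore meet the countably many instances one at a time, and then give the remaining points any allowed values.
\end{proof}

Fix two such models: $M$ with $(d_k)$ unbounded, and $M'$ with $(d_k)$ bounded. They are not isomorphic, since an isomorphism must preserve each $Q_k$.

\begin{Lemma}\label{Lem_T0}
\begin{enumerate}[(a)]
\item $T_0$ is complete and eliminates quantifiers.
\item $I(T_0,\aleph_0)\leqslant\aleph_0$.
\item For each $m$, there is an elementary bijection from the sorts $\Gamma,Z,X_0,\dots,X_m$ of $M$ onto the same sorts of $M'$.
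\end{enumerate}
\end{Lemma}
\begin{proof}
(a) Omit the constants $c_n$ and $b_{k,n}$. We show that an isomorphism between finite substructures of two models of (A1)--(A4) extends to any given element. Let $A$ be its domain. Elements of $\Gamma$ and $Z$ are added by (A1).

To add $x\in X_k$, we may assume by induction on $k$ that $\pi x,\zeta(x)\in A$. If $A\cap X_k=\emptyset$, we only need a point with prescribed images under $\pi$ and $\zeta$. It is given by (A4), with any $b$ and small enough $l$. Otherwise, choose $b$ and $l$ as in Remark \ref{Rem_cone}, and first add $l$ to $A$. The inequality $\ell(\pi x,\pi b)\geqslant l$ is now preserved by the isomorphism. So (A4) provides an image of $x$ in a cone that is in the correct position.

This proves quantifier elimination. Completeness follows, since (A5) determines the quantifier-free type of the constants.

(b) Attach the following invariants to a countable model.
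\begin{enumerate}[(i)]
\item The set of $k$ for which $Q_k\neq\emptyset$. It is an initial part of $\omega$.
\item Whether $P$ is empty, has a minimum, or neither.
\item If $P=\emptyset$, then each nonempty $Q_k$ is a singleton $\{a_k\}$, and $\pi a_{k+1}=a_k$. Record the set of $k$ with $\zeta(a_k)=0$. It is an initial part of $\omega$, after which the $\zeta(a_k)$ strictly increase. If they take infinitely many values, record also whether their set of upper bounds is empty, has a minimum, or neither.
\end{enumerate}
There are countably many possibilities. Let $A_0$ be the substructure generated by the constants, by the $a_k$ in case (iii), and by the minima in (ii) and (iii) when they exist. Two countable models $N,N'$ with the same invariants have isomorphic substructures $A_0$. We extend this isomorphism by back-and-forth.

At each stage the domain $A$ is $A_0$ together with finitely many points. Elements of $\Gamma$ and $Z$ are added as in Ehrenfeucht's example of a theory with three countable models, using (ii) and (iii). Let $x\in X_k\smallsetminus A$, where again $\pi x,\zeta(x)\in A$.

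If $x\notin Q_k$ or $A\cap Q_k\neq\emptyset$, then $\ell(x,\cdot)$ attains a maximum $l$ on $A\cap X_k$, say at $b$. Only finitely many cones at $(b,l)$ meet $A$, so we proceed as in (a).

Otherwise $x\in Q_k$ and $A\cap Q_k=\emptyset$. Since $x\notin A_0$, we have $P\neq\emptyset$. For each $b\in A\cap X_k$ and all large $n$, every point of $Q_k$ has the same order relation to $b$, and the same $\ell$-value with $b$, as $b_{k,n}$ has. So it suffices to find a point of $Q_k(N')$ with prescribed images $a\in Q_{k-1}(N')$ and $z$ under $\pi$ and $\zeta$. By (i), there is $y\in Q_k(N')$. By (ii), there is $l\in P(N')$, and we can choose it with $l\leqslant\ell(a,\pi y)$ if $k>0$. Applying (A4) at $(y,l)$ gives the required point.

(c) Run the back-and-forth from (b) on these sorts only, starting from the substructure generated by their constants and $a_0,\dots,a_m$. It contains only finitely many points of $Z$, so the last invariant in (iii) is not needed. The resulting bijection is elementary by (a).
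\end{proof}

\subsection{Passing to a weakly o-minimal theory}

By a \emph{fibration} we mean a $0$-definable surjection together with a $0$-definable linear ordering of its fibres, such that in the monster model every definable subset of a fibre is a finite union of convex sets.

In $T_0$, put $Y_0=Z$ and $Y_k=\{(a,z)\in X_{k-1}\times Z\mid z\text{ is allowed for }a\}$ for $k>0$. Consider the maps
\begin{equation}\label{Eq_chain}
X_k\to Y_k\to X_{k-1}\to\dots\to X_0\to Y_0\to\{*\}.
\end{equation}
Here $X_j\to Y_j$ sends $x$ to $(\pi x,\zeta(x))$, or to $\zeta(x)$ if $j=0$, and $Y_j\to X_{j-1}$ is the projection. Order the fibres as subsets of $X_j$ and $Z$, respectively.

These maps are fibrations by quantifier elimination. For $Y_j\to X_{j-1}$ this is immediate. On a fibre of $X_j\to Y_j$, the only nonconstant terms are $x$ and those of the form $\ell(x,b)$. Each $\ell(x,b)$ is monotone on either side of $b$, and $\ell(x,b)<\ell(x,b')$ is equivalent to $\ell(b,b')<\ell(x,b')$. So atomic formulae define finite unions of convex sets.

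The next lemma merges two consecutive fibrations into one.

\begin{Lemma}\label{Lem_tree}
Let $f:X\to Y$ and $g:Y\to W$ be fibrations in a complete theory $S$. Form $S^+$ by adding a sort $H$, a map $h:H\to Y$, and the structure of a dense $f^{-1}(y)$-space on each $h^{-1}(y)$.
\begin{enumerate}[(a)]
\item $S^+$ is complete, and every countable model of $S$ expands to a countable model of $S^+$. The old sorts acquire no new $0$-definable or definable sets.
\item Take two countable models of $S^+$ and a family of old sorts that includes those of $X$ and $Y$. Every elementary bijection between these sorts of the two models extends to an elementary bijection that includes $H$.
\item With the lexicographic order, $gh:H\to W$ is a fibration whose fibres are dense and without endpoints. Both $X$ and $Y$ are images of $0$-definable subsets of $H^2$ under $0$-definable maps.
\end{enumerate}
\end{Lemma}
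\begin{proof}
For existence, let $h^{-1}(y)$ consist of the finitely supported functions $f^{-1}(y)\to\mathbb Q$.

Remark \ref{Rem_cone} gives a back-and-forth argument between $\aleph_0$-saturated models: to add $x\in H$, first add $h(x)$ and the relevant value of $\ell$, and then choose a cone. It shows that the type of a tuple $(\bar x,\bar s)$, with $\bar x$ from $H$ and $\bar s$ from old sorts, is determined by two things:
\begin{itemize}
\item the order relations between those $x_i$ that lie in a common fibre;
\item the $S$-type of $\bar s$ together with the points $h(x_i)$ and $\ell(x_i,x_j)$.
\end{itemize}
This proves (a). Performing the same back-and-forth over a given bijection of old sorts proves (b).

For (c), consider a definable subset of a fibre of $gh$, and let $B$ be the finite set of its parameters from $H$. When $h(x)\notin h(B)$, membership of $x$ is a definable condition on $h(x)$ in the sense of $S$. As $g$ is a fibration, this part is a finite union of convex sets.

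Now let $y\in h(B)$. Divide $h^{-1}(y)$ into finitely many convex pieces, on each of which the position of $x$ relative to $B$ is fixed and a fixed $b\in B$ maximizes $\ell(x,b)$. To do so, cut at the points of $B$, and cut the interval between consecutive points $b<b'$ according to whether $\ell(x,b)>\ell(b,b')$. On each piece, Remark \ref{Rem_cone} shows that membership is a definable condition on $\ell(x,b)$ in the sense of $S$. This is a monotone function of $x$, and $f$ is a fibration, so again we get finitely many convex sets.

The remaining assertions follow from the density of the spaces $h^{-1}(y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Martin}]
For each $k$, apply Lemma \ref{Lem_tree} to the first two maps in \eqref{Eq_chain}, then to the resulting fibration and the next map, and so on. We end with a sort $H_k$ that is a dense order without endpoints, in which every definable subset is a finite union of convex sets.

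Doing this for $k=0,1,2,\dots$ gives a complete theory $T_1$. By Lemma \ref{Lem_tree}(a,b), each countable model of $T_0$ expands to a countable model of $T_1$, uniquely up to isomorphism. By Lemma \ref{Lem_tree}(c), every sort of $T_1$ is a $0$-definable image of a $0$-definable subset of a power of some $H_k$. So a model of $T_1$ is determined by the induced structure on its sorts $H_k$.

For $N\models T_1$, let $\widehat N$ be the ordered sum $H_0+H_1+\cdots$, with a relation symbol for each $0$-definable subset of each product $H_{k_1}\times\dots\times H_{k_n}$. Let $T=\Th(\widehat N)$; it does not depend on $N$. Let $L^m$ be the sublanguage consisting of $<$ and the symbols with all $k_i\leqslant m$.

The $L^m$-reduct of a model of $T$ consists of $H_0+\dots+H_m$, with its induced structure, followed by a dense order without endpoints that carries no other structure. Formulae in such a sum reduce to Boolean combinations of formulae about the two summands. Hence $T$ is weakly o-minimal. For the same reason, the type in $T$ of a tuple from the sets $H_k$ is determined by its type in $T_1$.

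A countable model of $T$ consists of some $\widehat N$ followed by a final part that carries only the order. This final part is empty, or has the order type of $\mathbb Q$ or of $1+\mathbb Q$. By Lemma \ref{Lem_T0}(b), $I(T,\aleph_0)\leqslant\aleph_0$.

Expand $M$ and $M'$ to countable models of $T_1$. Then $\widehat M\not\cong\widehat{M'}$. Let $\sigma$ be a sentence of $L_1(T)$. It is built by connectives and quantifiers from finitely many first-order formulae and the conjunctions of finitely many complete types $p_1,\dots,p_r$. Choose $m$ so large that these first-order formulae belong to $L^m$, and that each $p_i$ realized in $\widehat M$ or $\widehat{M'}$ has all its variables in $H_0\cup\dots\cup H_m$.

By Lemmas \ref{Lem_T0}(c) and \ref{Lem_tree}(b), there is an elementary bijection between the sets $H_0\cup\dots\cup H_m$ of the two models. Extend it by any order isomorphism between the remaining parts. The result is an isomorphism of the $L^m$-reducts that preserves the set of realizations of each $p_i$. So $\sigma$ has the same truth value in $\widehat M$ and $\widehat{M'}$. Therefore these two non-isomorphic models have the same $L_1(T)$-theory.
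\end{proof}

\end{document}
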